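\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,algorithm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Iterated integrals and deterministic low rank tensor recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that low rank tensors of any order can be recovered from polynomially many explicit
linear measurements, with no randomness in the measurements or in the algorithm. Every order-$d$
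tensor in $\R^{n\times\cdots\times n}$ of tensor train rank, or CP-rank, at most $r$ is recovered
exactly from $3(d+1)^2r^2n$ measurements in a number of arithmetic operations that is polynomial
in $d$, $n$ and $r$. For the tensor train rank and fixed $d\geq3$, this is optimal up to a constant.
Earlier deterministic recovery schemes need superpolynomially many measurements. Our measurements
are Taylor coefficients of iterated integrals, and the algorithm is a version of Prony's method in
which a differential operator replaces the annihilating polynomial. Polynomially many rank-one
measurements suffice for symmetric tensors of low rank, and for tensors of low CP-rank whose order
or mode size is bounded. In particular, we obtain explicit hitting sets of polynomial size for sums
of powers of linear forms in characteristic zero. Finally, we prove that minimization of the tensor
nuclear norm or of any theta norm needs at least $r^{d-1}n$ measurements for tensor train rank
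$r\leq\sqrt n$, whichever measurement map is used.
\end{abstract}

\maketitle

\section{Introduction and Motivation}

Most guarantees in compressive sensing concern random measurements. For exact data, however,
randomness is not needed. Prony's method reconstructs every $s$-sparse vector from $2s$ consecutive
Fourier coefficients \cite[Chapter 2]{FR}. It computes a polynomial that annihilates the data, reads
off the support from its roots, and then solves a small linear system.

For tensors of low rank, Rauhut and Stojanac \cite{RS} asked for a method that is tractable, has a
complete proof, and works with a nearly minimal number of measurements. On the basis of restricted
isometry estimates they expected that about $r^2n$ measurements should suffice in the tensor train
format. As a candidate they introduced the $\theta_k$-norms, which are semidefinite relaxations of
the tensor nuclear norm. Other approaches to the problem also rely on random measurements.
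Minimizing the nuclear norm of a matricization uses a number of measurements that is exponential in
the order \cite{MHWG}. The analysis of iterative hard thresholding in \cite{RSS} makes an assumption
on the iterates. The sketching methods of \cite{SRT,KVV,HINRS} are efficient, and their guarantees
hold with high probability for each fixed tensor.

This article gives a deterministic method that reaches the bound $r^2n$ for exact data, with a
constant that is only quadratic in the order. We attach to a tensor a power series, namely a linear
combination of iterated integrals whose coefficients are the entries of the tensor. The measurements
are the first Taylor coefficients of this series. If the tensor has low rank, then the series satisfies
a linear differential equation of low order, and such an equation can be computed from the
measurements. Its solutions play the role of the roots in Prony's method. They single out a small
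space of tensors containing the unknown one.

\subsection{Low rank matrix recovery}

A matrix in $\R^{n\times n}$ of rank at most $r$ can be recovered from $Crn$ Gaussian measurements
by nuclear norm minimization \cite{CP}. Forbes and Shpilka \cite{FS12} gave $4rn$ explicit
measurements, which may be taken of rank one, together with an efficient algebraic decoder. Thus
deterministic and random measurements are equally good for exact matrix data, up to a constant.

\subsection{Tensor recovery}

The CP-rank of a tensor $\X\in(\R^n)^{\otimes d}$ is the least number of tensors
$\mbf u_1\otimes\cdots\otimes\mbf u_d$ with sum $\X$. The tensor has tensor train (TT) rank at most
$r$ if
\begin{equation}\label{tt}
X_{i_1\ldots i_d}=\mbf G_1(i_1)\,\mbf G_2(i_2)\cdots\mbf G_d(i_d)
\end{equation}
with matrices $\mbf G_j(i)\in\R^{r_{j-1}\times r_j}$, where $r_0=r_d=1$ and all $r_j\leq r$
\cite{Os}. The TT-rank never exceeds the CP-rank. Modes of different sizes are covered by padding
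with zeros.

Explicit measurements for tensors go back to the tensor codes of Roth \cite{Roth}. Forbes and
Shpilka \cite{FS12} recover all tensors of CP-rank $r$ from $dn(2r)^{O(\log d)}$ measurements, and
they relate the problem to polynomial identity testing. A \emph{hitting set} for a class of
polynomials is a set of points on which no nonzero member of the class vanishes identically. The
explicit hitting sets for the TT-format in \cite{FS13,GKS} have quasi-polynomial size. For the CP-rank
the best bound known to us is $(dnr)^{O(\log\log r)}$ \cite{FSS,GKS}. We know of no better published
bound even for symmetric tensors, that is, for sums of powers of linear forms (diagonal depth-three
circuits), except when the number of variables is logarithmic \cite{FGS}. Reaching polynomial size for
this class is a well-known problem in algebraic complexity.

We prove the following results. In (a)--(c) the measurements are explicit and the recovery is
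deterministic. The number of arithmetic operations is polynomial in $d$, $n$, $r$ and the stated
bound on the number of measurements.
\begin{enumerate}
\item[(a)] Every tensor of TT-rank or CP-rank at most $r$ is recovered from
\[
m\leq3(d+1)^2r^2n
\]
measurements (Theorem~\ref{main}).
\item[(b)] Every symmetric tensor of CP-rank at most $r$ is recovered from $O(d^3r^2n)$ rank-one
measurements. Sums of $r$ powers of degree at most $d$ of affine forms in $n$ variables have an
explicit hitting set of this size (Theorems~\ref{hitting} and~\ref{symmetric}).
\item[(c)] Every tensor of CP-rank at most $r$ is recovered from $O(4^dd^2r^2n)$ rank-one
measurements, and also from $(dnr)^{O(1)}r^{2\log_2n}$ rank-one measurements
(Corollary~\ref{order} and Theorem~\ref{mode}). The first bound is polynomial for bounded order and
the second for bounded mode size.
\item[(d)] For $r^2\leq n$, minimization of the nuclear norm or of a $\theta_k$-norm cannot recover
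all tensors of TT-rank $r$ from fewer than $r^{d-1}n$ measurements of any kind
(Theorem~\ref{lower}). So for $d\geq4$ these norms cannot reach the bound in (a).
\end{enumerate}

The tools in Section~\ref{sec:int} are classical. For iterated integrals we refer to Chen \cite{Chen}.
Our proof of their independence follows \cite{DDMS}, and Lemma~\ref{mult} is a multiplicity estimate
in the tradition of Shidlovskii \cite{Shid} and of Bertrand and Beukers \cite{BB}. We recall the idea
of combining these two tools from a 2026 OpenAI preprint on hitting points for noncommutative
formulas. We cannot confirm that reference, but we claim neither this idea nor the mere injectivity
of our measurement map as our own. Our contributions are the recovery algorithm with its measurement
bound, the results on rank-one measurements, and the lower bound.

The results have the following limits. They concern exact data, and we prove no robustness to noise.
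The output is a TT-representation and not a CP-decomposition. The bound in (a) exceeds the number
$dr^2n$ of TT-parameters by a factor of order $d$. Finally, when both $n$ and $d$ are large and the
tensor is not symmetric, we do not obtain polynomially many measurements \emph{of rank one}.

\subsection{Some notation}

Let $[n]=\{1,\ldots,n\}$, $\T_j=(\R^n)^{\otimes j}$, $\T_0=\R$ and $\T=\bigoplus_{j\geq0}\T_j$. The
entries $Z_w$ of $\Z\in\T$ are indexed by the words $w$ over $[n]$, and only finitely many are
nonzero. For $i\in[n]$ we define linear maps $\sigma_i,\tau_i\colon\T\to\T$ which fix the first and the
last index, respectively:
\[
(\sigma_i\Z)_w=Z_{iw},\qquad(\tau_i\Z)_w=Z_{wi}.
\]
Every $\sigma_i$ commutes with every $\tau_k$. A subspace of $\T$ is \emph{$\tau$-closed} if it is
invariant under all $\tau_i$. The smallest such subspace containing $\Z$ is denoted by $\mc W(\Z)$.

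For $\X\in\T_d$ and $\mc S\subseteq[d]$, the matricization $\X^{\mc S}$ has its rows indexed by the
modes in $\mc S$. The column space of $\X^{[j]}$ is spanned by the tensors obtained from $\X$ by
applying $d-j$ of the maps $\tau_i$. Its row space is spanned by those obtained by applying $j$ of
the maps $\sigma_i$. We call
\[
\rho(\X)=\sum_{j=0}^d\rank\X^{[j]}=\dim\mc W(\X)
\]
the \emph{total rank} of $\X$. If the TT-rank is at most $r$, then $\rho(\X)\leq(d+1)r$.

All power series are formal, and $\ord F$ is the order of vanishing of $F$ at $z=0$. For a subspace
$\mc W\subseteq\T$ we write $\mc W[z]=\mc W\otimes\R[z]$ and $\mc W(z)=\mc W\otimes\R(z)$. Outside
Section~\ref{sec:theta}, the field $\R$ may be replaced by any field of characteristic zero.

\subsection{Structure of the paper}

Section~\ref{sec:int} introduces iterated integrals and proves the two facts about them that we need.
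Section~\ref{sec:tt} defines the measurement map, illustrates the method on $2\times2$ matrices, and
proves the main recovery theorem. Rank-one measurements are treated in Section~\ref{sec:one}, and
the comparison with the theta norms follows in Section~\ref{sec:theta}. The operation counts are
collected in Section~\ref{sec:complexity}.

\section{Iterated integrals}\label{sec:int}

For $i\in[n]$ let $\omega_i(z)=1/(1-iz)$.

\begin{definition}
The \emph{iterated integrals} $L_w\in\R[[z]]$ are given by
\[
L_\emptyset=1,\qquad L_{wi}(z)=\int_0^zL_w(t)\,\omega_i(t)\,dt .
\]
For $\Z\in\T(z)$ we set $h(\Z)=\sum_wZ_wL_w\in\R((z))$.
\end{definition}

The map $h$ is linear over $\R(z)$. Since $L_{wi}'=\omega_iL_w$, we have
\begin{equation}\label{nabla}
h(\Z)'=h(\nabla\Z),\qquad\text{where }\nabla\Z=\Z'+\sum_{i=1}^n\omega_i\,\tau_i\Z .
\end{equation}
To clear denominators, put
\[
Q=\prod_{i=1}^n(1-iz),\qquad D=Q\frac{d}{dz},\qquad\widetilde D=Q\nabla .
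\]
Then $Dh(\Z)=h(\widetilde D\Z)$. If $\mc W$ is $\tau$-closed, then $\widetilde D$ maps $\mc W[z]$ into
itself and raises the degree in $z$ by at most $n-1$.

\begin{lemma}\label{indep}
The map $h$ is injective on $\T(z)$.
\end{lemma}

\begin{proof}
Order the words first by length and then lexicographically. Suppose that the kernel is nonzero. Choose
a nonzero $\Z$ in it for which the largest word $w$ with $Z_w\neq0$ is as small as possible, and scale
it so that $Z_w=1$. By \eqref{nabla}, $\nabla\Z$ is in the kernel. It involves only words smaller than
$w$, so $\nabla\Z=0$.

Let $j$ be the length of $w$. We have $j\geq1$ because $h(1)=1$. Denote the components of $\Z$ of
orders $j$ and $j-1$ by $\Z_j$ and $\Z_{j-1}$. The equation $\nabla\Z=0$ gives
\[
\Z_j'=0,\qquad\Z_{j-1}'=-\sum_{i=1}^n\omega_i\,\tau_i\Z_j .
\]
Hence $\Z_j$ is constant. The derivative of a rational function has no nonzero residues, and the
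$\omega_i$ have simple poles at distinct points. Therefore $\tau_i\Z_j=0$ for all $i$. This means
$\Z_j=0$, a contradiction.
\end{proof}

The next lemma shows that a short initial segment of the series already detects a nonzero tensor of
low total rank.

\begin{lemma}\label{mult}
Let $\mc W\subseteq\T$ be $\tau$-closed of dimension at most $R$, and let $\Z\in\mc W[z]$ be nonzero
of degree at most $N$. Then
\[
\ord h(\Z)<R(N+1)+\tfrac12(n-1)R^2 .
\]
\end{lemma}

\begin{proof}
Fix a basis of $\mc W$ and regard the elements of $\mc W(z)$ as row vectors. Let $s\leq R$ be maximal
such that $\Z,\widetilde D\Z,\ldots,\widetilde D^{s-1}\Z$ are linearly independent over $\R(z)$. Let
$\mbf M$ be the polynomial matrix with these rows. By maximality and the product rule, its row space
over $\R(z)$ is invariant under $\nabla$.

Among the nonsingular $s\times s$ submatrices of $\mbf M$, choose $\mbf P$ such that
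$\ord\det\mbf P$ is minimal. By Cramer's rule, $\mbf B=\mbf P^{-1}\mbf M$ has no pole at $0$. It also
contains an $s\times s$ identity submatrix. Applying $\nabla$ to each row gives
$\nabla\mbf B=\mbf C\mbf B$ for some rational $s\times s$ matrix $\mbf C$. The identity columns show
that $\mbf C$ is a submatrix of $\nabla\mbf B$. Thus $\mbf C$ has no pole at $0$ either.

Let $\mbf g\in\R[[z]]^s$ be obtained by applying $h$ to the rows of $\mbf B$. It is nonzero by
Lemma~\ref{indep}, and $\mbf g'=\mbf C\mbf g$ by \eqref{nabla}. If we had $\mbf g(0)=\mbf0$, then
$\mbf g'$ would vanish to lower order than $\mbf C\mbf g$. Hence $\mbf g(0)\neq\mbf0$.

The entries of $\mbf P\mbf g$ are the series $D^kh(\Z)$, $0\leq k<s$, and each has order at least
$\ord h(\Z)-(s-1)$. Multiplying by the adjugate of $\mbf P$ shows that the same holds for the entries of
$(\det\mbf P)\,\mbf g$. Consequently,
\[
\ord h(\Z)-(s-1)\leq\ord\det\mbf P\leq\deg\det\mbf P\leq\sum_{k=0}^{s-1}\big(N+(n-1)k\big).
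\]
Since $s\leq R$, the claim follows.
\end{proof}

\section{Recovery of tensors of low TT-rank}\label{sec:tt}

Fix $d\geq1$ and a bound $R\geq1$ on the total rank, and set
\[
m=3nR^2 .
\]

\begin{definition}
The measurement map $\mc A\colon\T_d\to\R^m$ is given by $\mc A(\X)_k=\langle\mbf A_k,\X\rangle$,
where
\begin{equation}\label{meas}
(\mbf A_k)_{i_1\ldots i_d}=\sum_{0=k_0<k_1<\cdots<k_d=k}\ \prod_{j=1}^d
\frac{i_j^{\,k_j-k_{j-1}-1}}{k_j},\qquad k\in[m].
\end{equation}
\end{definition}

Expanding $\omega_i=\sum_{e\geq0}i^ez^e$ and integrating term by term shows that \eqref{meas} is the
coefficient of $z^k$ in $L_{i_1\ldots i_d}$. Thus, for $\mbf y=\mc A(\X)$,
\begin{equation}\label{data}
F_{\mbf y}:=\sum_{k=1}^my_kz^k\equiv h(\X)\pmod{z^{m+1}}.
\end{equation}

\subsection{An example in $\R^{2\times2}$}

For $n=d=2$ the first measurement matrices are
\[
\mbf A_1=\mbf0,\qquad
\mbf A_2=\frac12\begin{bmatrix}1&1\\1&1\end{bmatrix},\qquad
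\mbf A_3=\frac16\begin{bmatrix}3&5\\4&6\end{bmatrix}.
\]
Let $\X=\mbf e_1\otimes\mbf e_2$, so that $h(\X)=L_{12}=\frac12z^2+\frac56z^3+\cdots$. We have
$(1-2z)L_{12}'=L_1$ and $(1-z)L_1'=1$. Hence $h(\X)$ is annihilated by the composition
\[
\frac{d}{dz}\,(1-z)\,\frac{d}{dz}\,(1-2z)\,\frac{d}{dz}.
\]
The solutions of this operator are spanned by $1$, $L_2$ and $L_{12}$. They correspond to the tensors
$1$, $\mbf e_2$ and $\mbf e_1\otimes\mbf e_2$, each of which arises from the previous one by adding a
mode on the left. So $\X$ can be built from the operator one mode at a time. We now show that the same
is true in general, even for an operator that has additional solutions.

\subsection{General $d$th-order tensors}

Let $N=(n-1)(2R-1)$, and let $\mc L$ be the real vector space of differential operators
\[
\Lambda=\sum_{k=0}^{2R-1}p_k(z)D^k,\qquad p_k\in\R[z],\quad\deg p_k\leq N-(n-1)k .
\]
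Its dimension is
\[
\dim\mc L=2R(N+1)-(n-1)R(2R-1)=R(N+2).
\]
We allow about twice the necessary order so that the coefficients can have low degree. This trade-off
is familiar from computer algebra \cite{BCLSS}.

Write $\widetilde\Lambda=\sum_kp_k\widetilde D^k$. For $\Z\in\T_\ell$, the element
$\widetilde\Lambda\Z$ lies in $\mc W(\Z)[z]$, has degree at most $N$, and satisfies
$h(\widetilde\Lambda\Z)=\Lambda h(\Z)$. By Lemma~\ref{mult},
\begin{equation}\label{gap}
\Lambda h(\Z)=0\qquad\text{or}\qquad
\ord\Lambda h(\Z)<\rho(\Z)(N+1)+\tfrac12(n-1)\rho(\Z)^2 .
\end{equation}
The first step is to find an annihilator of the whole series from its truncation.

\begin{lemma}\label{annih}
Let $\X\in\T_d$ with $\rho(\X)\leq R$, and let $\mbf y=\mc A(\X)$. Then the linear system
\begin{equation}\label{pade}
\Lambda F_{\mbf y}\equiv0\pmod{z^{m-2R}}
\end{equation}
has a nonzero solution $\Lambda\in\mc L$, and every solution satisfies $\Lambda h(\X)=0$.
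\end{lemma}

\begin{proof}
An operator in $\mc L$ lowers the order of vanishing by at most $2R-1$. By \eqref{data},
condition \eqref{pade} is therefore equivalent to $\ord\Lambda h(\X)\geq m-2R$. We have
\[
R(N+1)+\tfrac12(n-1)R^2\leq\tfrac52(n-1)R^2+R\leq m-2R .
\]
So by \eqref{gap}, the condition is equivalent to $\Lambda h(\X)=0$.

The linear map $\Lambda\mapsto\widetilde\Lambda\X$ takes values in the polynomials of degree at most
$N$ with coefficients in $\mc W(\X)$. These form a space of dimension at most $R(N+1)<\dim\mc L$.
Hence some nonzero $\Lambda$ has $\widetilde\Lambda\X=0$, and then $\Lambda h(\X)=0$.
\end{proof}

The second step corresponds to finding the roots in Prony's method. For $\Lambda\in\mc L$ and
$\ell\geq0$ define
\[
\mc K_\ell=\{\Z\in\T_\ell:\Lambda h(\Z)=0\}.
\]

\begin{lemma}\label{roots}
For every nonzero $\Lambda\in\mc L$ the following statements hold.
\begin{enumerate}
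\item[1)] $\sum_{\ell\geq0}\dim\mc K_\ell\leq2R-1$.
\item[2)] For $\ell\geq1$,
\begin{equation}\label{recursion}
\mc K_\ell=\{\Z\in\R^n\otimes\mc K_{\ell-1}:\Lambda h(\Z)\equiv0\pmod{z^{2m}}\}.
\end{equation}
\item[3)] The map $\mc A$ is injective on $\mc K_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The solutions in $\R[[z]]$ of a nonzero linear differential equation of order at most $2R-1$ form a
real vector space of dimension at most $2R-1$. By Lemma~\ref{indep}, $h$ embeds
$\bigoplus_\ell\mc K_\ell$ in this space. This proves 1).

Let $\Z\in\mc K_\ell$ with $\ell\geq1$. Lemma~\ref{indep} gives $\widetilde\Lambda\Z=0$. The map
$\sigma_i$ commutes with all $\tau_k$, and hence with $\widetilde\Lambda$. Thus
$\widetilde\Lambda\sigma_i\Z=0$, so that
\begin{equation}\label{closed}
\sigma_i\mc K_\ell\subseteq\mc K_{\ell-1}.
\end{equation}
Since $\Z=\sum_i\mbf e_i\otimes\sigma_i\Z$, we obtain
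$\mc K_\ell\subseteq\R^n\otimes\mc K_{\ell-1}$.

Now let $\Z$ be any element of $\R^n\otimes\mc K_{\ell-1}$. By \eqref{closed}, the row space of
$\Z^{[j]}$ is contained in $\mc K_{\ell-j}$ for $1\leq j\leq\ell$. Together with 1) this gives
$\rho(\Z)\leq2R$. The bound in \eqref{gap} is then at most
\[
2R(N+1)+2(n-1)R^2\leq6(n-1)R^2+2R\leq2m .
\]
So the congruence in \eqref{recursion} forces $\Lambda h(\Z)=0$. This proves 2).

Finally, a nonzero $\Z\in\mc K_d$ has $\rho(\Z)\leq2R$, as we just saw. Lemma~\ref{mult} with degree
zero yields $\ord h(\Z)<2R+2(n-1)R^2\leq m$. Hence $\mc A(\Z)\neq\mbf0$.
\end{proof}

\begin{algorithm}
\caption{Recovery of a tensor of total rank at most $R$}\label{alg}
\textbf{Input:} $n$, $d$, $R$ and $\mbf y=\mc A(\X)$.
\begin{enumerate}
\item[1)] Find a nonzero solution $\Lambda\in\mc L$ of the linear system \eqref{pade}.
\item[2)] Set $\mc K_0=\R$ if $\Lambda1=0$, and $\mc K_0=\{0\}$ otherwise.
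\item[3)] For $\ell=1,\ldots,d$, compute a basis of $\mc K_\ell$ from \eqref{recursion}. Store each
basis element by its coordinates in $\R^n\otimes\mc K_{\ell-1}$.
\item[4)] Solve the linear system $\mc A(\Z)=\mbf y$ for $\Z\in\mc K_d$.
\end{enumerate}
\textbf{Output:} the tensor $\Z$, in the TT-representation given by the stored coordinates.
\end{algorithm}

We can now state the main result.

\begin{theorem}\label{main}
Algorithm~\ref{alg} recovers every $\X\in\T_d$ with $\rho(\X)\leq R$ from the $m=3nR^2$ measurements
\eqref{meas}, using a number of arithmetic operations that is polynomial in $d$, $n$ and $R$. In
particular, every tensor of TT-rank or CP-rank at most $r$ is recovered from $3(d+1)^2r^2n$
measurements.
\end{theorem}

\begin{proof}
By Lemma~\ref{annih}, step 1) succeeds and $\X\in\mc K_d$. By Lemma~\ref{roots}, step 3) computes the
spaces $\mc K_\ell$ correctly, and $\X$ is the only solution in step 4). The operations are counted in
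Section~\ref{sec:complexity}. For the last statement take $R=(d+1)r$.
\end{proof}

\begin{remark}
Let $d\geq3$ and $r\leq n$. Every tensor in the subspace
$\R^r\otimes\R^n\otimes\R^r\otimes\mbf e_1\otimes\cdots\otimes\mbf e_1$ has TT-rank at most $r$. Hence
no method can work with fewer than $r^2n$ linear measurements. For the TT-rank and fixed order,
Theorem~\ref{main} is therefore optimal up to a constant.
\end{remark}

\section{Rank-one measurements}\label{sec:one}

A rank-one measurement has the form $\langle\X,\mbf u_1\otimes\cdots\otimes\mbf u_d\rangle$. The
tensors $\mbf A_k$ are in general not of rank one. On symmetric tensors, however, the iterated
integrals combine to products of logarithms, and the measurements can be computed from point
evaluations.

\subsection{Symmetric tensors}

Consider the curve $\mbf L(z)=(L_1(z),\ldots,L_n(z))$ with $L_i(z)=-\frac1i\log(1-iz)$, and its
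truncation
\[
\mbf c_{n,M}(z)=\Big(\sum_{k=1}^M\frac{i^{k-1}}{k}z^k\Big)_{i\in[n]} .
\]
For $f\in\R[x_1,\ldots,x_n]$, let $\mc D(f)$ be the span of $f$ and its partial derivatives of all
orders. Define $\iota(f)\in\T$ by
\[
\iota(f)_{i_1\ldots i_j}=\frac{\partial^jf}{\partial x_{i_1}\cdots\partial x_{i_j}}(\mbf0).
\]

\begin{lemma}\label{logs}
We have $\dim\mc W(\iota(f))=\dim\mc D(f)$ and $h(\iota(f))=f(\mbf L(z))$.
\end{lemma}

\begin{proof}
The map $\iota$ is linear and injective, and $\tau_i\iota(f)=\iota(\partial f/\partial x_i)$. This
gives the first claim. We prove the second by induction on the degree of $f$. It is clear for
constants. In general, both sides have constant term $f(\mbf0)$. By \eqref{nabla}, the induction
hypothesis and the chain rule, both have derivative
$\sum_i\omega_i\,(\partial f/\partial x_i)(\mbf L(z))$.
\end{proof}

\begin{theorem}\label{hitting}
Let $M=nR^2$. The points
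\[
\mbf c_{n,M}(t),\qquad t=0,1,\ldots,dM,
\]
form a hitting set for the polynomials $f$ in $n$ variables with $\deg f\leq d$ and
$\dim\mc D(f)\leq R$. In particular, linear combinations of $r$ powers of affine forms, with exponents
at most $d$, have an explicit hitting set of size at most $d(d+1)^2r^2n+1$.
\end{theorem}

\begin{proof}
Let $f\neq0$. Lemmas~\ref{mult} and~\ref{logs} give
\[
\ord f(\mbf L(z))<R+\tfrac12(n-1)R^2\leq M .
\]
The polynomial $f(\mbf c_{n,M}(z))$ agrees with $f(\mbf L(z))$ modulo $z^{M+1}$, so it is nonzero. Its
degree is at most $dM$, and hence it cannot vanish at $dM+1$ points.

All derivatives of a power of an affine form are multiples of lower powers of the same form. So in the
second statement we may take $R=(d+1)r$.
\end{proof}

\begin{theorem}\label{symmetric}
Let $m=3nR^2$. Every symmetric tensor $\X\in\T_d$ with $\rho(\X)\leq R$ can be recovered from the
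rank-one measurements
\[
\langle\X,\mbf c_{n,m}(t)^{\otimes d}\rangle,\qquad t=0,1,\ldots,dm,
\]
in a number of operations that is polynomial in $d$, $n$ and $R$. For CP-rank at most $r$, these are
$3d(d+1)^2r^2n+1$ measurements.
\end{theorem}

\begin{proof}
Let $f(\mbf x)=\langle\X,\mbf x^{\otimes d}\rangle$, so that $\iota(f)=d!\,\X$. Interpolation yields
the polynomial $f(\mbf c_{n,m}(z))$. By Lemma~\ref{logs}, its coefficients of $z,\ldots,z^m$ form the
vector $d!\,\mc A(\X)$. Now apply Theorem~\ref{main}.
\end{proof}

\subsection{Tensors of bounded order}

A general tensor is a block of a symmetric one. This gives rank-one measurements for which the exponent
of $r$ does not depend on the order.

\begin{corollary}\label{order}
Every $\X\in\T_d$ of CP-rank at most $r$ can be recovered from $3\cdot4^dd^2r^2n+1$ explicit rank-one
measurements, in a number of operations that is polynomial in $2^d$, $n$ and $r$.
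\end{corollary}

\begin{proof}
Regard $f(\mbf u_1,\ldots,\mbf u_d)=\langle\X,\mbf u_1\otimes\cdots\otimes\mbf u_d\rangle$ as a form of
degree $d$ in $dn$ variables. It is a sum of at most $r$ products of $d$ linear forms. The derivatives
of such a product lie in the span of its $2^d$ subproducts, so $\dim\mc D(f)\leq2^dr$. By
Lemma~\ref{logs} and Theorem~\ref{symmetric}, the symmetric tensor $\iota(f)$ is recovered from
$3d\cdot dn\cdot4^dr^2+1$ values of $f$. Each value is a rank-one measurement of $\X$. Restricting the
$j$th index of $\iota(f)$ to the variables in $\mbf u_j$, for every $j$, gives $\X$.
\end{proof}

\subsection{Tensors of bounded mode size}

For small $n$ and large $d$, we first reduce the order to
\[
k=\lfloor\log_2r\rfloor .
\]
The reduction combines the rank concentration technique of \cite{ASS,FSS} with color coding
\cite{AYZ}. We use the following result of Naor, Schulman and Srinivasan \cite{NSS}. For
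$1\leq\kappa\leq d$ one can construct, in time polynomial in $2^\kappa$ and $d$, a family
$\mc F_\kappa$ of at most $2^{O(\kappa)}\log(2d)$ maps $[d]\to[\kappa]$ such that every
$\kappa$-element subset of $[d]$ is mapped bijectively by some member. For $\kappa>d$ we put
$\mc F_\kappa=\emptyset$.

Assume $n\geq2$. Write $\mc F_{k+1}=\{\chi_1,\ldots,\chi_E\}$ and define
\[
a_j(t)=\prod_{e=1}^E(t-e)^{n^{\chi_e(j)-1}},\qquad
\mbf v(x)=(1,x,\ldots,x^{n-1}),\qquad
\mbf p_j(t)=\mbf v(a_j(t)).
\]

\begin{lemma}\label{concentration}
Let $\X\in\T_d$ be nonzero of CP-rank at most $r$. There is a set $\mc S\subseteq[d]$ with
$|\mc S|\leq k$ such that the contraction of $\X$ with $\mbf p_j(t)$ in all modes $j\notin\mc S$ does
not vanish identically in $t$.
\end{lemma}

\begin{proof}
Let $f(x_1,\ldots,x_d)=\langle\X,\mbf v(x_1)\otimes\cdots\otimes\mbf v(x_d)\rangle$. Choose $\mc S$
minimal under inclusion such that $f$ stays nonzero after the substitutions $x_j=a_j(t)$,
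$j\notin\mc S$. Suppose that $|\mc S|>k$.

Take $\mc S'\subseteq\mc S$ of size $k+1$. Assign constants to the $x_j$ with
$j\in\mc S\setminus\mc S'$ so that the resulting polynomial $g(\mbf x,t)$, with
$\mbf x=(x_j)_{j\in\mc S'}$, is still nonzero. By minimality, $g$ vanishes under each single
substitution $x_j=a_j(t)$, $j\in\mc S'$. The CP-decomposition of $\X$ shows that
$g\in\mc V\otimes\R[t]$, where $\mc V$ is a space of dimension at most $r$ of polynomials in $\mbf x$
with individual degrees below $n$.

Choose $e$ such that $\chi_e$ is bijective on $\mc S'$. The products
$\mbf a(t)^\alpha=\prod_{j\in\mc S'}a_j(t)^{\alpha_j}$ with $0\leq\alpha_j<n$ vanish at $t=e$ to
pairwise different orders. Sort the monomials $\mbf x^\alpha$ by increasing order of vanishing. By
Gaussian elimination, $\mc V$ has a basis
$g_b=\mbf x^{\alpha_b}+(\text{later monomials})$ with distinct $\alpha_b$. Write
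$g=\sum_bc_b(t)g_b$ and substitute $x_j=a_j(t)\xi_j$. The result is
\[
\sum_bc_b(t)\,\mbf a(t)^{\alpha_b}\big(\xi^{\alpha_b}+O(t-e)\big).
\]
In its expansion in powers of $t-e$, the lowest nonzero coefficient is a combination of the monomials
$\xi^{\alpha_b}$. So this coefficient has at most $r$ monomials. It also vanishes on each of the $k+1$
hyperplanes $\xi_j=1$.

A nonzero polynomial in $\kappa$ variables that vanishes on all hyperplanes $\xi_j=1$ has at least
$2^\kappa$ monomials. This follows by induction: as a polynomial in the last variable it has at least
two nonzero coefficients, and each of them vanishes on the other hyperplanes. We obtain
$r\geq2^{k+1}$, which contradicts the choice of $k$.
\end{proof}

\begin{theorem}\label{mode}
Every $\X\in\T_d$ of CP-rank at most $r$ can be recovered from $(dnr)^{O(1)}r^{2\log_2n}$ explicit
rank-one measurements, in a number of operations that is polynomial in this bound.
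\end{theorem}

\begin{proof}
We first construct a set $\mc H$ of rank-one tensors such that no nonzero $\X$ of CP-rank at most $r$
is orthogonal to all of them. Let $\mc S$ be as in Lemma~\ref{concentration} and $\kappa=|\mc S|$. The
contraction in that lemma has degree at most $T=dEn^{k+1}$ in $t$. Fix $t\in\{0,\ldots,T\}$ at which it
is nonzero, and put
\[
\Phi(\mbf u)=\Big\langle\X,\bigotimes_{j=1}^d\big(\mbf p_j(t)+\mbf u_j\big)\Big\rangle,
\qquad\mbf u=(\mbf u_1,\ldots,\mbf u_d)\in\R^{dn}.
\]
If $\kappa=0$, then $\Phi(\mbf0)\neq0$.

Otherwise, choose $\chi\in\mc F_\kappa$ that is bijective on $\mc S$, and give the variables in
$\mbf u_j$ the color $\chi(j)$. Let $g$ be the part of $\Phi$ that has degree exactly one in each
color. It is nonzero, because it contains the part of $\Phi$ that involves exactly the blocks
$\mbf u_j$ with $j\in\mc S$. Each rank-one term of $\X$ contributes to $\Phi$ a product with one factor
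for each color. It therefore contributes to $g$ a product of $\kappa$ linear forms. Hence
\[
\dim\mc D(g)\leq2^\kappa r\leq r^2 .
\]
By Theorem~\ref{hitting} with $M=dnr^4$, we have $g(\mbf u)\neq0$ for $\mbf u=\mbf c_{dn,M}(s)$ and some
$s\in\{0,\ldots,kM\}$.

For $\mc B\subseteq[\kappa]$, let $\mbf u^{\mc B}$ arise from $\mbf u$ by setting all blocks with colors
outside $\mc B$ to zero. By inclusion and exclusion, $g(\mbf u)$ is the coefficient of
$\varepsilon^\kappa$ in
\[
\sum_{\mc B\subseteq[\kappa]}(-1)^{\kappa-|\mc B|}\,\Phi(\varepsilon\mbf u^{\mc B}).
\]
This polynomial has degree at most $d$ in $\varepsilon$. So $\Phi(\varepsilon\mbf u^{\mc B})\neq0$ for
some $\mc B$ and some $\varepsilon\in\{0,\ldots,d\}$. Let $\mc H$ consist of the tensors
$\bigotimes_j\mbf p_j(t)$ and $\bigotimes_j(\mbf p_j(t)+\varepsilon\mbf u_j^{\mc B})$ for all choices
of $t,\kappa,\chi,s,\mc B,\varepsilon$. It does not depend on $\X$, and
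\[
|\mc H|\leq(dnr)^{O(1)}n^k\leq(dnr)^{O(1)}r^{\log_2n}.
\]

Recovery now follows by the interpolation argument familiar from learning weighted automata
\cite{BBBKV}. Let $\mc H_{<j}$ and $\mc H_{>j}$ consist of the products of the first $j-1$ factors and
of the last $d-j$ factors of the members of $\mc H$. These sets have the same property as $\mc H$ for
tensors of their respective orders, as one sees by padding with factors $\mbf e_1$. We measure
\[
\langle\X,\mbf P\otimes\mbf e_i\otimes\mbf P'\rangle,\qquad
j\in[d],\quad\mbf P\in\mc H_{<j},\quad i\in[n],\quad\mbf P'\in\mc H_{>j}.
\]
These are at most $dn|\mc H|^2$ rank-one measurements.

Let $\mc W_0=\R$, and for $j\geq1$ let $\mc W_j$ be the column space of $\X^{[j]}$. All elements of the
row and column spaces of $\X^{[j]}$ have CP-rank at most $r$. Pairing with $\mc H_{>j}$ is therefore
injective on the row space. It follows that the contractions of $\X$ with the tensors
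$\mbf P'\in\mc H_{>j}$ span $\mc W_j$. These contractions lie in $\mc W_{j-1}\otimes\R^n$, and pairing
with the tensors $\mbf P\otimes\mbf e_i$ is injective on that space. Given a basis of $\mc W_{j-1}$, we
thus find each contraction by solving a linear system in at most $rn$ unknowns, and we select a basis
of $\mc W_j$ among them. For $j=d$ the contraction is $\X$ itself.
\end{proof}

\section{Comparison with $\theta_k$-norm minimization}\label{sec:theta}

We recall the definition from \cite{RS}. Let $\mbf x$ be a tensor of variables. The ideal $J_d$ is
generated by $\|\mbf x\|_F^2-1$ and the order-two minors of all matricizations of $\mbf x$. Consider
the affine polynomials that are congruent modulo $J_d$ to a sum of squares of polynomials of degree at
most $k$. The unit ball of the $\theta_k$-norm is the set on which all of them are nonnegative. One has
$\|\cdot\|_{\theta_1}\leq\|\cdot\|_{\theta_k}\leq\|\cdot\|_*$, where $\|\cdot\|_*$ is the tensor
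nuclear norm.

\begin{theorem}\label{lower}
Let $d\geq3$ and $r^2\leq n$, and let $\|\cdot\|$ be the nuclear norm or a $\theta_k$-norm. Let
$\mc M\colon\T_d\to\R^m$ be linear. If every $\X$ of TT-rank at most $r$ minimizes $\|\Z\|$ subject to
$\mc M(\Z)=\mc M(\X)$, then $m\geq r^{d-1}n$.
\end{theorem}

\begin{proof}
Define $\X_0$ by
$\langle\X_0,\mbf u_1\otimes\cdots\otimes\mbf u_d\rangle=\mbf U_1\mbf U_2\cdots\mbf U_d$, where the
matrix $\mbf U_j$ is filled with distinct coordinates of $\mbf u_j$. Here $\mbf U_1$ is $1\times r$,
$\mbf U_d$ is $r\times1$, and the others are $r\times r$. Then $\X_0$ has TT-rank at most $r$, and
$\|\X_0\|_F^2=r^{d-1}$.

Let $\X$ arise from $\X_0$ by applying independent uniformly random orthogonal maps to the $d$ modes.
Its second moment matrix is $r^{d-1}n^{-d}$ times the identity. Let $\Pi$ be the orthogonal projection
onto $(\ker\mc M)^\perp$. We can then fix $\X$ with $\|\Pi\X\|_F^2\leq mr^{d-1}n^{-d}$. Splitting
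$\Pi\X$ into $n^{d-1}$ fibers and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{small}
\|\Pi\X\|\leq\|\Pi\X\|_*\leq n^{(d-1)/2}\|\Pi\X\|_F\leq\sqrt{mr^{d-1}/n}.
\end{equation}

Next we bound $\|\X\|$ from below. By Lagrange's identity,
$\|\mbf A\|_F^2\|\mbf B\|_F^2-\|\mbf A\mbf B\|_F^2$ is a sum of squares of bilinear forms in the
matrices $\mbf A$ and $\mbf B$. Applying this repeatedly shows that
\[
\prod_{j=1}^d\|\mbf u_j\|_2^2-\langle\X,\mbf u_1\otimes\cdots\otimes\mbf u_d\rangle^2
\]
is a sum of squares of multilinear forms. So there are tensors $\mbf H_a$ such that the quadratic form
\[
q(\mbf x)=\|\mbf x\|_F^2-\langle\X,\mbf x\rangle^2-\sum_a\langle\mbf H_a,\mbf x\rangle^2
\]
vanishes on all rank-one tensors. Two monomials $x_\alpha x_\beta$ and $x_\gamma x_\delta$ give the same
monomial in the $\mbf u_j$ exactly when $\{\alpha_j,\beta_j\}=\{\gamma_j,\delta_j\}$ for all $j$. In that
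case their difference is zero or, up to sign, an order-two minor of a matricization. Hence $q\in J_d$,
and
\[
1-\langle\X,\mbf x\rangle\equiv\tfrac12\big(1-\langle\X,\mbf x\rangle\big)^2
+\tfrac12\sum_a\langle\mbf H_a,\mbf x\rangle^2\pmod{J_d}.
\]
It follows that $\langle\X,\Z\rangle\leq\|\Z\|_{\theta_1}$ for all $\Z$. In particular,
$\|\X\|\geq\|\X\|_F^2=r^{d-1}$. Since $\Pi\X$ is feasible, the hypothesis and \eqref{small} give
$r^{d-1}\leq\sqrt{mr^{d-1}/n}$, which is the claim.
\end{proof}

\section{Computational Complexity}\label{sec:complexity}

As in \cite{FS12}, we count arithmetic operations and tests for zero. No tensor is ever stored entry by
entry.

Suppose that $\Z\in\T_\ell$ is given in the form \eqref{tt}. Then $h(\Z)=\mbf Y_\ell$, where
\[
\mbf Y_0=1,\qquad\mbf Y_j(z)=\int_0^z\mbf Y_{j-1}(t)\sum_{i=1}^n\omega_i(t)\,\mbf G_j(i)\,dt .
\]
Thus the first $K$ coefficients of $h(\Z)$ can be computed in a number of operations that is polynomial
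in $K$, $\ell$, $n$ and the sizes of the matrices $\mbf G_j(i)$. In particular, $\mc A$ can be applied
efficiently to tensors in the TT-format.

Step 1) of Algorithm~\ref{alg} is a linear system with $O(nR^2)$ equations and unknowns. In step 3),
the stored coordinates represent every basis element of $\R^n\otimes\mc K_{\ell-1}$ in the form
\eqref{tt}, with matrices of size at most $2R$. There are fewer than $2nR$ such elements. For each we
compute $2m+2R$ coefficients of its series and apply $\Lambda$. Then we solve a system of $2m$
equations. Step 4) has $m$ equations and fewer than $2R$ unknowns. The total is polynomial in $d$, $n$
and $R$, which completes the proof of Theorem~\ref{main}.

Theorem~\ref{symmetric} and Corollary~\ref{order} add one univariate interpolation. In
Theorem~\ref{mode}, the bases of the spaces $\mc W_j$ are likewise stored in the TT-format, so their
inner products with rank-one tensors are products of small matrices.

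The measurements are also explicit in terms of bits. By \eqref{meas}, $k!\,\mbf A_k$ has integer entries
of size at most $k!\,(2n)^k$. The same formula is a TT-representation of $\mbf A_k$, with
$k_1,\ldots,k_{d-1}$ as summation indices. The points $\mbf c_{n,M}(t)$ have rational coordinates whose
length is polynomial in $M$, $\log n$ and $\log(t+2)$. Hence the hitting set of Theorem~\ref{hitting} can
be written down by a deterministic Turing machine in time polynomial in $d$, $n$ and $R$.

\end{document}
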